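\documentclass{amsproc}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Tr}{\mathcal{T}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}
\title[Isomorphism in Rank Two]{Isomorphism of rank-two transformations is not Borel}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the isomorphism relation on weakly mixing transformations of rank two is a complete analytic set. Thus the theorem of Foreman, Rudolph and Weiss that isomorphism is Borel in rank one does not extend to any larger bound on the rank. We also show that the rank-two transformations that are isomorphic to their inverse form a complete analytic set.
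\end{abstract}

\maketitle

\section{Introduction}

One of the oldest problems in ergodic theory asks how to tell whether two ergodic measure-preserving transformations are isomorphic. For example, eigenvalues decide the question for transformations with discrete spectrum, and entropy decides it for Bernoulli shifts. In \cite{FRW}, Foreman, Rudolph and Weiss proved that nothing of this kind is possible in general: the isomorphic pairs of ergodic transformations form a complete analytic set, and in particular not a Borel set. This was later extended to diffeomorphisms of the torus \cite{FW}, to weakly mixing diffeomorphisms \cite{Ku}, and to Kakutani equivalence \cite{GK}. The paper \cite{FRW} also contains a positive result, namely that isomorphism is Borel on the rank-one transformations. Its proof rests on King's Weak Closure Theorem \cite{Ki86}, according to which the powers of a rank-one transformation are dense in its centralizer. As far as we know, it has remained open for every $r\geq2$ whether isomorphism is Borel on the transformations of rank at most $r$. A related question of Rodriguez Hertz \cite[Section 2.2]{Open} asks for the complexity of isomorphism within a Kakutani class, such as the class of the odometers, which contains all ergodic transformations of finite rank.

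For finite rank the known results point in both directions. These transformations have zero entropy and finite spectral multiplicity \cite{Fe}, and in the mixing case their powers have finite index in their centralizer \cite{Ki88}. In topological dynamics, conjugacy of minimal subshifts of finite rank was recently shown to be hyperfinite \cite{Hyp}. On the other hand, Kwiatkowski and Lacroix \cite{KL} showed that in rank two the weak closure of the powers can have infinite index in the centralizer, so the argument of \cite{FRW} is not available.

In this paper we show that isomorphism is complete analytic already in rank two, even for weakly mixing transformations. As in \cite{FRW} we reduce the set of ill-founded trees to the isomorphism relation, but the construction is different. We first convert a tree into an infinite system of linear equations over $\Z$. Each unknown is then represented by an extension of a fixed base system, whose automorphisms over the base are the powers of a single map.

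To identify these automorphisms we adapt the argument by which Gaebler, Kastner, Silva, Xu and Zhou \cite{GKSXZ}, following del Junco \cite{dJ} and Gao and Hill \cite{GH}, proved that partially bounded rank-one transformations have trivial centralizers. There, an alignment of two names either passes exactly to the next block or is destroyed on all of it, so that a commuting map which is mostly aligned is a power. We use this dichotomy along the fibers of the extension instead of along the orbits. This leaves the orbits free to be almost periodic, which is what keeps the rank equal to two. Finally, a commutator with an involution turns an arbitrary isomorphism into one that fixes the base.

We also consider isomorphism to the inverse. Hill \cite{Hi} gave an explicit criterion for this property for canonically bounded rank-one transformations, and \cite{GKSXZ} gives one for partially bounded transformations. For general ergodic transformations the property is complete analytic \cite{FRW}. We show that it is complete analytic in rank two.

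Section~\ref{S:rank} recalls the definitions, and Lemma~\ref{L:tree} attaches equations to a tree. In Section~\ref{S:ex} we construct the transformations and check that they are weakly mixing and of rank two. Section~\ref{S:prelim} approximates isomorphisms by permutations and develops the dichotomy between good and bad positions. Theorem~\ref{T:main} is the main result, and Section~\ref{S:inv} treats the inverse.

\section{Finite-Rank Systems and Trees}\label{S:rank}

\subsection{Notations}
A transformation is an invertible measure-preserving map of a nonatomic Lebesgue probability space, and identities between measurable maps hold almost everywhere. We write $\Aut$ for the Polish group of transformations of $[0,1)$ with the weak topology. Finite sets carry the uniform measure, and $\Prob$ denotes probability. For odd $q$ we identify $\Z/q$ with the set of integers of absolute value less than $q/2$.

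\subsection{Finite-Rank Transformations}
A transformation has \emph{rank at most $r$} if, for any finitely many measurable sets and any $\delta>0$, there are $r$ disjoint Rokhlin towers such that each of the sets is within $\delta$ of a union of levels. This is a $G_\delta$ condition in $\Aut$, as are ergodicity and weak mixing. Isomorphism is therefore an analytic relation on each class defined by these conditions and their negations.

Rank-one transformations have simple spectrum \cite{Fe}. Simple spectrum passes to factors and forces the centralizer to be abelian. So a transformation that has a factor with nonabelian centralizer is not of rank one.

\subsection{Limits of Permutations}
Our examples are defined by periodic approximation, in the manner of Katok and Stepin \cite{KS}. Let $X_1,X_2,\dots$ be finite sets with measure-preserving maps $\pi_n\colon X_{n+1}\to X_n$. We write $\pi_{m,n}\colon X_n\to X_m$ for the compositions, and $\xi=(\xi_n)$ for a point of the inverse limit $X$. The space $X$ carries the measure under which every $\xi_n$ is uniform.

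\begin{lem}\label{L:limit}
Let $(X_n,\pi_n)$ and $(X'_n,\pi'_n)$ be two such sequences and let $F_n\colon X_n\to X'_n$ be bijections. Let $e_n$ be the proportion of $X_{n+1}$ on which $\pi'_nF_{n+1}\neq F_n\pi_n$, and suppose that $\sum e_n<\infty$. Then there is an isomorphism of measure spaces $F=\lim F_n\colon X\to X'$ such that, for almost every $\xi$, we have $(F\xi)_n=F_n\xi_n$ for all large $n$. Moreover
\[\Prob\big((F\xi)_n\neq F_n\xi_n\big)\leq\sum_{k\geq n}e_k,\]
and such limits respect composition.
\end{lem}

\begin{proof}
By the Borel--Cantelli lemma the points $F_n\xi_n$ are eventually compatible. This defines $F\xi$ and gives the estimate. The law of $(F\xi)_m$ is the limit of the laws of $\pi'_{m,n}F_n\xi_n$, which are uniform, so $F$ preserves measure. The assertion about composition follows from the eventual equalities. Finally, the maps $F_n^{-1}$ satisfy the hypothesis with the same $e_n$, and their limit inverts $F$.
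\end{proof}

\subsection{Trees and Linear Equations}
A \emph{tree} is a nonempty set of finite sequences of nonnegative integers that is closed under taking initial segments. It is \emph{ill-founded} if it has an infinite branch. In the Polish space of trees the ill-founded ones form a complete analytic set \cite[27.1]{Ke}. The next lemma is a concrete form of the fact, going back to Makkai \cite{Ma} (see also Solecki \cite{So}), that closed subgroups of $\Z^{\N}$ can encode trees of arbitrary countable height.

\begin{lem}\label{L:tree}
To every tree $\Tr$ one can attach integer linear forms
\[\ell_k(x)=\sum_{i=1}^kc_{ki}x_i,\qquad |c_{ki}|\leq3,\quad k\geq1,\]
with $\ell_1(x)=x_1$ and with each $\ell_k$ depending continuously on $\Tr$, so that the system
\begin{equation}\label{E:system}
\ell_k(x)=0\qquad(k\geq2)
\end{equation}
in integers $x_1,x_2,\dots$ has the following properties.
\begin{enumerate}
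\item If $\Tr$ is ill-founded, there is a solution with any prescribed value of $x_1$.
\item If there is a solution with $x_1\neq0$, then $\Tr$ is ill-founded.
\end{enumerate}
\end{lem}

\begin{proof}
Let $s$ range over the finite sequences of pairs $(j,p)$ with $j\geq0$ and $p\in\{2,3\}$. Write $\bar s$ for the sequence of first entries of $s$, and $s(j,p)$ for $s$ followed by $(j,p)$. Take unknowns $u_s$ and $v_{s,j,p}$, and the equations
\[u_s=v_{s,0,2}+v_{s,0,3},\qquad v_{s,j,p}=u_{s(j,p)}+p\,v_{s,j+1,p},\qquad \theta_su_s=0,\]
where $\theta_s=0$ if $\bar s\in\Tr$ and $\theta_s=1$ otherwise. Number the unknowns so that $x_1=u_\emptyset$. Number the equations from $2$ on, independently of $\Tr$, inserting zero forms so that the $k$th involves only $x_1,\dots,x_k$.

For (1), let $\alpha$ be a branch. Suppose that $\bar s$ is an initial segment of $\alpha$, that $u_s$ has been chosen, and that $j$ is the next entry of $\alpha$. Choose integers with
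\[u_s=2^ju_{s(j,2)}+3^ju_{s(j,3)},\]
and put $v_{s,i,p}=p^{j-i}u_{s(j,p)}$ for $i\leq j$. Starting from any $u_\emptyset$, and setting all the remaining unknowns equal to zero, we obtain a solution.

For (2), suppose that $u_s\neq0$ in some solution. Then $\bar s\in\Tr$, and $v_{s,0,p}\neq0$ for some $p$. If every $u_{s(j,p)}$ vanished, $v_{s,0,p}$ would be divisible by all powers of $p$. So $u_{s(j,p)}\neq0$ for some $j$, and repeating this step produces a branch.
\end{proof}

\section{Examples}\label{S:ex}

Fix a tree, its forms $\ell_k$, and a parameter $a\in\{-1,0,1\}$. We put $a_1=a$ and $a_k=0$ for $k\geq2$.

\subsection{The Finite Stages}
Choose once and for all distinct primes $p_1,r_1,p_2,r_2,\dots$ greater than $5$. The group
\[H_n=\Z/5\times\prod_{i\leq n}\Z/p_i^n\times\prod_{k\leq n}\Z/r_k\]
is cyclic, with generator $\one=(1,\dots,1)$. We write its elements as
\[\eta=(w,y_1,\dots,y_n,z_1,\dots,z_n).\]
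The coordinate $y_i$ will carry the unknown $x_i$, and $z_k$ will test the $k$th equation. The coordinate $w$ is needed only in Section~\ref{S:inv}.

Let $L_1=1$. Given $L_n$, set
\[X_n=\{0,\dots,L_n-1\}\times H_n\times\{\pm1\},\qquad h_n=L_n|H_n|,\qquad M_n=2^nh_n^2,\]
and define
\[T_n(b,\eta,\sigma)=\begin{cases}(b+1,\eta,\sigma)&\text{if }b<L_n-1,\\(0,\eta+\one,\sigma)&\text{if }b=L_n-1.\end{cases}\]
This permutation has two cycles of length $h_n$, distinguished by the \emph{sign} $\sigma$. We call $(b,\sigma)$ the \emph{base} of the point $(b,\eta,\sigma)$.

A \emph{table} is a tuple $\gamma=(\gamma_i,\zeta_i)_{i\leq n}$ of functions on the integers of absolute value at most $3\sum_{i\leq n}p_i^{n+1}$, where $\gamma_i$ has values in $\Z/p_i^n$ and $\zeta_i$ has values in $\Z/r_i$. Tables play the role of Ornstein's random spacers \cite{Or}, except that we shall use all of them in turn. Let $\Gamma_n$ be the set of tables, and let $\bar\gamma$ be obtained from $\gamma$ by replacing each of its functions $g$ by $t\mapsto-g(-t)$.

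We next form a list of triples $(\chi,\gamma,\varphi)$, called \emph{frames}.
\begin{itemize}
\item List the pairs $(\chi,\gamma)\in\{\pm1\}\times\Gamma_n$ in an order in which $\chi$ alternates.
\item Write this list three times, attaching $\varphi=0$ the first two times and $\varphi=1$ the third time.
\item Append the resulting list in reverse order, with each $(\chi,\gamma,\varphi)$ replaced by $(\chi,\bar\gamma,L_n-\varphi)$.
\end{itemize}
There are $12|\Gamma_n|$ frames, numbered from $0$. In each sixth of the list, $\varphi$ is constant, $\chi$ alternates, and every pair $(\chi,\gamma)$ occurs once. Put $L_{n+1}=12|\Gamma_n|M_n$. Nothing so far depends on the tree or on $a$.

We can now define $\pi_n=\pi_n^a\colon X_{n+1}\to X_n$. Given $(b',\eta',\sigma')\in X_{n+1}$, write $b'=jM_n+s$ with $0\leq s<M_n$, and let $(\chi,\gamma,\varphi)$ be the $j$th frame. Set
\begin{equation}\label{E:pi}
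\pi_n(b',\eta',\sigma')=T_n^{\,s+\varphi}(0,\eta,\sigma),
\end{equation}
where $\sigma=\chi\sigma'$ and $\eta\in H_n$ has the coordinates
\begin{align}
y_i&=\chi\big(y'_i+\gamma_i(\beta_i)\big)\bmod p_i^n,\label{E:y}\\
z_k&=\chi\big(z'_k+\zeta_k(\ell_k(y')+\sigma'a_k)\big),\label{E:z}\\
w&=\kappa(\sigma)\kappa(\sigma')^{-1}w'.\label{E:w}
\end{align}
Here the $y'_i$ are regarded as integers, $\beta_i$ is the integer nearest to $y'_i/p_i^n$, and $\kappa(1)=2$, $\kappa(-1)=1$ in $\Z/5$. The $p_i$ intervals of $p_i^n$ consecutive integers on which $\beta_i$ is constant will be called \emph{blocks}.

In words, each cycle of $T_{n+1}$ is cut into runs of length $M_n$, and each run is wrapped many times around one cycle of $T_n$.

\subsection{The Limit and Its Factors}
For a uniform point of $X_{n+1}$ the variables $s,j,\eta',\sigma'$ are independent, and $\chi$ and $\gamma$ are independent and uniform. Since $h_n$ divides $M_n$,
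\begin{equation}\label{E:unif}
\text{given $j,\eta',\sigma'$, the point \eqref{E:pi} is uniform on the cycle of sign $\chi\sigma'$.}
\end{equation}
In particular $\pi_n$ preserves measure. Let $X^a$ be the inverse limit, and let $\sigma_n$ denote the sign of $\xi_n$. By \eqref{E:unif}, $\xi_{n}$ is uniform even conditionally on $\sigma_{n+1}$. So the signs $\sigma_n$ are pairwise independent.

We have $\pi_nT_{n+1}=T_n\pi_n$ unless $s=M_n-1$. Lemma~\ref{L:limit} therefore gives a transformation $T=\lim T_n$ of $X^a$ with $\Prob((T\xi)_n\neq T_n\xi_n)\leq2/M_n$. Consequently the set
\[G_n=\{\xi:(T^t\xi)_n=T_n^t\xi_n\text{ for }0\leq t\leq h_n\}\]
satisfies
\begin{equation}\label{E:G}
1-\Prob(G_n)\leq2^{1-n}/h_n.
\end{equation}

\begin{defn}
A set $I$ of coordinates among $w,y_1,z_1,y_2,z_2,\dots$ is \emph{closed} if it contains $y_1,\dots,y_k$ whenever it contains $z_k$. For closed $I$, let $X_{n,I}$ be the quotient of $X_n$ that keeps only the base and the coordinates in $I$.
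\end{defn}

The maps $T_n$ and $\pi_n$ pass to these quotients, and we keep the same names for them. The inverse limit $X_I^a$, always equipped with $T$, is a factor of $X^a$. The permutation $T_n$ still has two cycles on $X_{n,I}$, of a common length dividing $h_n$, and \eqref{E:unif} and \eqref{E:G} still hold. If $z_1\notin I$, then $X_I^a$ does not depend on $a$ and we write $X_I$. We abbreviate
\[B=X_\emptyset,\qquad Y=X_{\{y_1\}}.\]
An isomorphism $R\colon X_I^a\to X_I^{a'}$ is \emph{fiberwise} if $(R\xi)_n$ and $\xi_n$ have the same base for all $n$.

There are two evident kinds of isomorphism. If $w\notin I$, the change of sign $(b,\eta,\sigma)\mapsto(b,\eta,-\sigma)$ commutes with $T_n$ and carries $\pi_n^a$ to $\pi_n^{-a}$. It gives isomorphisms
\[\tau\colon X_I^a\to X_I^{-a},\qquad\tau^2=\mathrm{Id}.\]
The second kind comes from solutions of the equations. For a sequence $x$ of integers, let $S_n^x$ be the permutation of $X_{n,I}$ that adds $\sigma x_i$ to each coordinate $y_i$ of a point of sign $\sigma$. It commutes with $T_n$.

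\begin{lem}\label{L:shift}
Let $I$ be closed, and suppose that $\ell_k(x)=a_k-a'_k$ whenever $z_k\in I$. Then there is a fiberwise isomorphism $S^x\colon X_I^a\to X_I^{a'}$. If $I$ is finite, it is $\lim S_n^x$.
\end{lem}

\begin{proof}
First let $I$ be finite and $n$ large. Suppose that, for each $y_i\in I$, the integers $y'_i$ and $y'_i+\sigma'x_i$ lie in the same block. Then $\beta_i$ is the same for both, and
\[\ell_k(y'+\sigma'x)+\sigma'a'_k=\ell_k(y')+\sigma'a_k\qquad(z_k\in I).\]
Since $\chi\sigma'=\sigma$, formulas \eqref{E:pi}--\eqref{E:w} give $\pi_n^{a'}S_{n+1}^x=S_n^x\pi_n^a$ at such a point. The remaining points have proportion at most $\sum_{y_i\in I}|x_i|p_i^{-n}$, so Lemma~\ref{L:limit} applies.

In general, $X_I^a$ is the inverse limit of the factors given by the finite closed subsets of $I$. The maps just constructed on these factors are compatible, and together they define $S^x$.
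\end{proof}

We write $S$ for $S^x$ when $x=(1,0,0,\dots)$. On $Y$ this is an automorphism with $\tau S\tau=S^{-1}$. It has infinite order, since for $t\neq0$ its $t$th power moves $\xi_n$ for all large $n$.

\begin{prop}\label{P:rank}
Let $I$ be closed and contain $y_1$. Then $X_I^a$ is weakly mixing and has rank exactly two. It can be realized as an element of $\Aut$ that depends continuously on the tree.
\end{prop}

\begin{proof}
The atoms of $\xi_n$ have measure at least $1/(2h_n)$. Consider the two sets $G_n\cap\{\xi_n=(0,0,\pm1)\}$ and their iterates during one cycle of $T_n$. There is one iterate in each atom, and by \eqref{E:G} it fills all but a fraction $2^{2-n}$ of that atom. So the rank is at most two. It is not one, because the automorphisms $S$ and $\tau$ of the factor $Y$ do not commute.

Suppose that $f\circ T=\lambda f$ with $f\neq0$. Since $|f|$ is invariant, it is enough to treat bounded $f$. Let $f_n$ be the conditional expectation of $f$ given $\xi_n$, so that $f_n\to f$ in $L^2$. Put $N_n=L_{n+1}/6$. Let $A_n$ and $A'_n$ be the events that the frame of $\xi_{n+1}$ lies in the first and in the second sixth of the list. Both are independent of $\xi_n$. On $G_n\cap G_{n+1}$ we have
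\[(T^{N_n}\xi)_n=\xi_n\ \text{ if }\xi\in A_n,\qquad(T^{N_n}\xi)_n=(T\xi)_n\ \text{ if }\xi\in A'_n.\]
Approximating $f$ by $f_n$, we obtain
\[|\lambda^{N_n}-1|\,\|f1_{A_n}\|_2\to0,\qquad|\lambda^{N_n}-\lambda|\,\|f1_{A'_n}\|_2\to0.\]
Both norms tend to $\|f\|_2/\sqrt6$, so $\lambda=1$. Then $f=h_n^{-1}\sum_{t<h_n}f\circ T^t$. By \eqref{E:G} this is within $o(1)$ in $L^2$ of $h_n^{-1}\sum_{t<h_n}f_n(T_n^t\xi_n)$, which is a function of $\sigma_n$. As $\sigma_n$ and $\sigma_{n+1}$ are independent, $f$ is constant.

Finally, divide $[0,1)$ into $|X_{n,I}|$ equal intervals, labeled by the points of $X_{n,I}$. Do this inductively, so that the intervals of stage $n+1$ inside the interval labeled $v$ are labeled by $\pi_n^{-1}(v)$, in an order fixed in advance. This identifies $X_I^a$ with $[0,1)$, and the labeling at stage $n$ depends only on $\ell_1,\dots,\ell_{n-1}$. If two trees give the same such forms, then outside a set of measure $4/M_n$ the two transformations send each point into the same interval of stage $n$. Continuity follows.
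\end{proof}

\section{Preliminaries}\label{S:prelim}

Throughout this section $I$ is closed. An automorphism of the finite system $(X_{n,I},T_n)$ acts on each of the two cycles by some power of $T_n$, possibly followed by the change of sign. The automorphisms that preserve the base of every point are the \emph{shifts}
\[(b,\eta,\sigma)\mapsto(b,\eta+\sigma\delta^\sigma,\sigma),\]
each given by two group elements $\delta^{+}$ and $\delta^{-}$.

The following lemma is a two-tower version of King's argument for flat stacks \cite{Ki01}; see also \cite{JRR}.

\begin{lem}\label{L:approx}
Let $R\colon X_I^a\to X_I^{a'}$ be an isomorphism. There are automorphisms $R_n$ of $(X_{n,I},T_n)$ such that, for every $m$,
\begin{equation}\label{E:approx}
\lim_{n\to\infty}\Prob\big(\pi_{m,n}^{a'}R_n\xi_n\neq(R\xi)_m\big)=0.
\end{equation}
If $R$ is fiberwise, the $R_n$ can be taken to be shifts.
\end{lem}

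\begin{proof}
Let $\nu_n$ be the law of $(\xi_n,(R\xi)_n)$, and let $\bar\nu_n$ be the average of its images under $(T_n\times T_n)^t$ for $0\leq t<h_n$. The pair $((T^t\xi)_n,(T^tR\xi)_n)$ also has law $\nu_n$. So by \eqref{E:G}, $\nu_n$ and $\bar\nu_n$ differ by at most $2^{2-n}$ on every set.

The measure $\bar\nu_n$ is invariant under $T_n\times T_n$. Hence it is a convex combination of uniform measures on orbits, and each orbit is the graph of an equivariant bijection from a cycle to a cycle. Since the marginals are uniform, the sign pairs $(+,+)$ and $(-,-)$ have equal mass, and so do $(+,-)$ and $(-,+)$. Pairing the orbits accordingly, we write $\bar\nu_n$ as a convex combination of uniform measures on graphs of automorphisms. If $R$ is fiberwise, only shifts occur.

Choose functions $f_{m,n}$ such that $\Prob(f_{m,n}(\xi_n)\neq(R\xi)_m)\to0$ as $n\to\infty$, for each $m$. Let $\Delta_n(v,v')$ be the sum of $2^{-m}$ over those $m\leq n$ for which $f_{m,n}(v)\neq\pi_{m,n}^{a'}v'$. Then $\int\Delta_n\,d\nu_n\to0$, and hence $\int\Delta_n\,d\bar\nu_n\to0$. It suffices to take an automorphism $R_n$ in the decomposition of $\bar\nu_n$ over whose graph the mean of $\Delta_n$ is at most $\int\Delta_n\,d\bar\nu_n$.
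\end{proof}

\begin{lem}\label{L:factor}
An isomorphism $R\colon X_I^a\to X_I^{a'}$ induces an isomorphism $X_{I'}^a\to X_{I'}^{a'}$ for every closed $I'\subset I$. The automorphism it induces on $B$ commutes with $\tau$.
\end{lem}

\begin{proof}
Every automorphism of $(X_{n,I},T_n)$ passes to $X_{n,I'}$. By \eqref{E:approx}, the image of $R\xi$ in $X_{I'}^{a'}$ is therefore a measurable function of the image of $\xi$ in $X_{I'}^a$. The same holds for $R^{-1}$, which proves the first statement.

Now let $\xi\in G_{n+1}$, and suppose that the frame of $\xi_{n+1}$ is not the last one in its sixth of the list. Applying $T^{M_n}$ preserves $s$ and $\sigma'$ and advances to the next frame, which has the same $\varphi$ and the opposite $\chi$. So in $B$ we have $(T^{M_n}\xi)_n=(\tau\xi)_n$ with probability tending to one. Thus $T^{M_n}\to\tau$ weakly on $B$, and every automorphism of $B$ commutes with $\tau$.
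\end{proof}

For the rest of this section fix $i$, write $p=p_i$, and work in the factor $X_{\{y_i\}}$ at stages $n\geq i$. If $v$ is a point of a finite stage, $v+d$ denotes the point obtained by adding $d$ to its coordinate $y_i$. Over a fixed base, $\pi_n$ maps each block bijectively onto $\Z/p^n$. The blocks thus correspond to the occurrences of one rank-one word inside the next, and the following definition and proposition are modeled on those in \cite[Section 4]{GKSXZ}.

\begin{defn}
Let $d\in\Z/p^{n+1}$. A position $y'\in\Z/p^{n+1}$ is \emph{good} for $d$ if $y'$ and $y'+d$ lie in the same block, and \emph{bad} otherwise.
\end{defn}

\begin{prop}\label{P:dich}
Let $v=(b',y',\sigma')$ be uniform on one cycle of stage $n+1$, and let $d\in\Z/p^{n+1}$. Define $D\in\Z/p^n$ by $\pi_n(v+d)=\pi_n(v)+D$. Then $D$ depends only on $y'$ and the frame, and:
\begin{enumerate}
\item $y'$ is good with probability $\max(0,1-|d|/p^n)$;
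\item if $y'$ is good, then $D\equiv\chi d\pmod{p^n}$;
\item conditionally on $\chi$ and on a bad value of $y'$, $D$ is uniform in $\Z/p^n$.
\end{enumerate}
\end{prop}

\begin{proof}
Statement (1) holds because the blocks are intervals of length $p^n$ in a cycle of length greater than $2p^n$. Let $\beta$ and $\beta^*$ be the indices of the blocks of $y'$ and $y'+d$. By \eqref{E:pi} and \eqref{E:y},
\[D=\chi\big(d+\gamma_i(\beta^*)-\gamma_i(\beta)\big).\]
This gives (2). It also gives (3), since distinct entries of a uniform table are independent and uniform.
\end{proof}

It follows that a misalignment at any stage, however late, is visible at stage $i$.

\begin{lem}\label{L:gap}
Let $v$ be uniform on one cycle of stage $n\geq i$, and let $d\in\Z/p^n$ be nonzero. Then
\[\Prob\big(\pi_{i,n}(v+d)=\pi_{i,n}(v)\big)\leq p^{-i}.\]
\end{lem}

\begin{proof}
For any $d$, denote this probability by $g_n(d)$. It is the same for the two cycles, by the symmetry $\tau$. Over a fixed base, $\pi_{i,n}$ sends the uniform measure on $\Z/p^n$ to that on $\Z/p^i$. If $d$ is uniform, the coordinates $y_i$ of $v$ and $v+d$ are independent given the base. So the mean of $g_n$ is $p^{-i}$.

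Clearly $g_i(d)=0$ for $d\neq0$. Let $d\in\Z/p^{n+1}$ be nonzero and put $\theta=\max(0,1-|d|/p^n)$. Proposition~\ref{P:dich} and \eqref{E:unif} give
\[g_{n+1}(d)=\theta\,\frac{g_n(d)+g_n(-d)}2+(1-\theta)p^{-i}.\]
If $\theta>0$, then $0<|d|<p^n$, so $d$ is nonzero modulo $p^n$. The lemma follows by induction.
\end{proof}

\section{Proof of the Main Theorem}\label{S:main}

\begin{thm}\label{T:main}
There is a continuous map from trees to pairs of weakly mixing rank-two transformations such that the two transformations are isomorphic if and only if the tree is ill-founded. Hence isomorphism is complete analytic on the weakly mixing transformations of rank two, and on the ergodic transformations of rank at most $r$ for every $r\geq2$.
\end{thm}

The main step is a converse to Lemma~\ref{L:shift}.

\begin{lem}\label{L:fiber}
Let $I$ be closed and let $C\colon X_I^a\to X_I^{a'}$ be a fiberwise isomorphism. Then there are integers $x_i$, one for each $y_i\in I$, such that $\ell_k(x)=a_k-a'_k$ whenever $z_k\in I$. If $y_1\in I$, then $C$ induces the power $S^{x_1}$ on $Y$.
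\end{lem}

\begin{proof}
Let $C_n$ be the shifts given by Lemma~\ref{L:approx}. We compare two consecutive ones by setting
\[v=C_n\xi_n,\qquad v^*=\pi_n^{a'}C_{n+1}\xi_{n+1}.\]
These points of $X_{n,I}$ have the same base. By \eqref{E:approx}, for every $m$,
\begin{equation}\label{E:cauchy}
\lim_{n\to\infty}\Prob\big(\pi_{m,n}^{a'}v\neq\pi_{m,n}^{a'}v^*\big)=0.
\end{equation}
As in \eqref{E:pi}, we write $\xi_{n+1}=(jM_n+s,\eta',\sigma')$ and $\sigma=\chi\sigma'$.

\emph{Step 1: the unknowns.} Fix $y_i\in I$ and let $p=p_i$. On the cycle of sign $\sigma$, the shift $C_n$ adds $\sigma d_n^\sigma$ to $y_i$, for certain integers $d_n^\pm$ with $|d_n^\pm|<p^n/2$. Let $D_n\in\Z/p^n$ be the difference between the coordinates $y_i$ of $v^*$ and $v$. Given $j,\eta',\sigma'$, the value of $D_n$ is fixed and $v$ is uniform on a cycle. By Lemma~\ref{L:gap},
\[\Prob\big(\pi_{i,n}^{a'}v\neq\pi_{i,n}^{a'}v^*\big)\geq(1-p^{-i})\,\Prob(D_n\neq0).\]
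So \eqref{E:cauchy} gives $\Prob(D_n\neq0)\to0$.

Apply Proposition~\ref{P:dich} on the cycle of sign $\sigma'$, with $d=\sigma'd_{n+1}^{\sigma'}$. Conditionally on a bad position, $D_n$ is uniform. So the probability of a bad position tends to zero, and therefore $|d_{n+1}^\pm|<p^n/2$ for large $n$. At a good position,
\[D_n\equiv\sigma\big(d_{n+1}^{\sigma'}-d_n^\sigma\big)\pmod{p^n}.\]
Each of the four values of $(\sigma,\sigma')$ has probability $1/4$. Hence, for large $n$, we have $d_{n+1}^{\sigma'}\equiv d_n^\sigma\pmod{p^n}$ for all four. Both sides have absolute value less than $p^n/2$, so they are equal.

Thus there is an integer $x_i$ such that $d_n^+=d_n^-=x_i$ for all large $n$. For $i=1$, this and \eqref{E:approx} show that $C$ induces $S^{x_1}$ on $Y$.

\emph{Step 2: the equations.} Fix $z_k\in I$, and suppose that $e=\ell_k(x)+a'_k-a_k$ is nonzero. Let $n$ be large, and let $A_n$ be the event that the integers $y'_i$ and $y'_i+\sigma'x_i$ lie in the same block for every $i\leq k$. This event depends only on $\eta'$ and $\sigma'$, and its probability tends to one.

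On $A_n$ the points $v$ and $v^*$ have the same coordinates $y_1,\dots,y_k$. By \eqref{E:z}, their coordinates $z_k$ differ by
\[\chi\big(\zeta_k(t+\sigma'e)-\zeta_k(t)\big),\qquad t=\ell_k(y')+\sigma'a_k,\]
plus a term that depends only on $\sigma$ and $\sigma'$. As $e\neq0$, this difference is uniform in $\Z/r_k$ given $\eta'$, $\sigma'$ and $\chi$.

By \eqref{E:y} and \eqref{E:z}, if two points have the same base and the same $y_1,\dots,y_k$ but different $z_k$, then so do their projections to every lower stage $m\geq k$. Hence
\[\Prob\big(\pi_{k,n}^{a'}v\neq\pi_{k,n}^{a'}v^*\big)\geq(1-1/r_k)\,\Prob(A_n),\]
which contradicts \eqref{E:cauchy}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Let $I$ consist of all coordinates except $w$, and send a tree to the pair $(X_I^0,X_I^1)$. By Proposition~\ref{P:rank} these are weakly mixing transformations of rank two, and they depend continuously on the tree.

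If the tree is ill-founded, Lemma~\ref{L:tree} gives a solution of \eqref{E:system} with $x_1=-1$. By Lemma~\ref{L:shift}, $S^x$ is an isomorphism from $X_I^0$ to $X_I^1$.

Conversely, let $R\colon X_I^0\to X_I^1$ be any isomorphism. Consider the composition $C=R\tau R^{-1}\tau$, that is,
\[X_I^{-1}\xrightarrow{\ \tau\ }X_I^{1}\xrightarrow{\ R^{-1}\ }X_I^0\xrightarrow{\ \tau\ }X_I^0\xrightarrow{\ R\ }X_I^1.\]
By Lemma~\ref{L:factor} it induces the identity on $B$, so it is fiberwise. Lemma~\ref{L:fiber} now gives a solution of \eqref{E:system} with $x_1=-2$. By Lemma~\ref{L:tree} the tree is ill-founded.
\end{proof}

\begin{rmk}
Ergodic transformations of finite rank are loosely Bernoulli of zero entropy, and their spectral multiplicity is at most their rank \cite{Fe}. So isomorphism is complete analytic on the Kakutani class of the odometers, which answers the complexity question of Rodriguez Hertz for this class. It is also complete analytic on the ergodic transformations of spectral multiplicity at most two.
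\end{rmk}

\section{Rank-two transformations isomorphic to their inverse}\label{S:inv}

In this section we use the full system $X^a$, including the coordinate $w$.

\begin{thm}\label{T:inv}
The transformation $T$ of $X^1$ is isomorphic to its inverse if and only if the tree is ill-founded. Hence the weakly mixing rank-two transformations that are isomorphic to their inverse form a complete analytic set.
\end{thm}

The symmetry of the list of frames identifies the inverse.

\begin{prop}\label{P:rev}
The system $(X^a,T^{-1})$ is isomorphic to $(X^{-a},T)$.
\end{prop}

\begin{proof}
Let $J_n(b,\eta,\sigma)=(L_n-1-b,-\eta,\sigma)$. Then $J_nT_n=T_n^{-1}J_n$. In the notation of \eqref{E:pi}, applying $J_{n+1}$ replaces $s$ by $M_n-1-s$, the frame by $(\chi,\bar\gamma,L_n-\varphi)$, and $\eta'$ by $-\eta'$. If we also replace $a$ by $-a$, formulas \eqref{E:y}--\eqref{E:w} produce $-\eta$ in place of $\eta$. Since $T_n^{M_n}$ is the identity,
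\begin{align*}
\pi_n^{-a}J_{n+1}(b',\eta',\sigma')&=T_n^{-s-\varphi}\,T_n^{L_n-1}(0,-\eta,\sigma)\\
&=T_n^{-s-\varphi}J_n(0,\eta,\sigma)=J_n\pi_n^a(b',\eta',\sigma').
\end{align*}
So $\lim J_n$ is the required isomorphism.
\end{proof}

Without the coordinate $w$, the map $\tau$ would always be an isomorphism from $X^1$ to $X^{-1}$. The next lemma shows that $w$ rules out every isomorphism that inverts $S$, as $\tau$ does.

\begin{lem}\label{L:orient}
If $R\colon X^a\to X^{a'}$ is an isomorphism, then the automorphism it induces on $Y$ commutes with $S$.
\end{lem}

\begin{proof}
Let $R_n$ be given by Lemma~\ref{L:approx}. We first show that $R_n$ preserves each cycle for all large $n$.

If two points of $X_n$ of sign $\sigma$ differ only in $w$, call their difference in $w$, divided by $\kappa(\sigma)$, their \emph{separation}. By \eqref{E:w}, the projections preserve separation. So adding $\kappa(\sigma_n)$ to the coordinate $w$ of each $\xi_n$ defines a measure-preserving map $Z$ of $X^a$.

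Suppose that $R_n$ exchanges the cycles for infinitely many $n$. For such $n$, the separation of $R_n(Z\xi)_n$ from $R_n\xi_n$ is $\kappa(\sigma_n)/\kappa(-\sigma_n)$. In $\Z/5$ this equals $2$ if $\sigma_n=1$, and $-2$ if $\sigma_n=-1$. By \eqref{E:approx}, with probability tending to one it is also the separation of $(RZ\xi)_1$ from $(R\xi)_1$, which does not depend on $n$. So a subsequence of $(\sigma_n)$ converges in probability. This is impossible, as the signs are pairwise independent and uniform.

Now work in $Y$, where $S=\lim S_n$ and $S_n$ adds $\sigma$ to $y_1$. For large $n$, $R_n$ preserves each cycle and hence commutes with $S_n$. Put $\varepsilon_m=\sum_{k\geq m}p_1^{-k}$. By the proof of Lemma~\ref{L:shift}, each of the equalities $(S\xi)_m=S_m\xi_m$ and $\pi_{m,n}S_n=S_m\pi_{m,n}$ fails with probability at most $\varepsilon_m$. Therefore, outside a set of measure $2\varepsilon_m+o(1)$ as $n\to\infty$,
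\[(RS\xi)_m=\pi_{m,n}R_nS_n\xi_n=\pi_{m,n}S_nR_n\xi_n=S_m(R\xi)_m=(SR\xi)_m.\]
Letting $n$ and then $m$ tend to infinity gives $RS=SR$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:inv}]
By Propositions~\ref{P:rank} and~\ref{P:rev}, it is enough to show that $X^1$ and $X^{-1}$ are isomorphic exactly when the tree is ill-founded. If it is ill-founded, apply Lemma~\ref{L:shift} to a solution of \eqref{E:system} with $x_1=2$.

Conversely, let $R\colon X^1\to X^{-1}$ be an isomorphism. We use the same letter for the maps it induces by Lemma~\ref{L:factor}.

First take $I=\{y_1,z_1\}$. By Lemma~\ref{L:shift}, $S$ gives isomorphisms $X_I^1\to X_I^0$ and $X_I^0\to X_I^{-1}$. So $Q=S^{-1}RS^{-1}$ is an automorphism of $X_I^0$, and $Q\tau Q^{-1}\tau$ is a fiberwise one by Lemma~\ref{L:factor}. Lemma~\ref{L:fiber} shows that the latter induces a power $S^t$ on $Y$, and since $\ell_1(x)=x_1$ it also gives $t=0$. Thus $Q$ commutes with $\tau$ on $Y$. By Lemma~\ref{L:orient} we have $R=S^2Q$ on $Y$. Hence
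\begin{equation}\label{E:four}
R\tau R^{-1}\tau=S^2\tau S^{-2}\tau=S^4\quad\text{on }Y.
\end{equation}

Next let $I$ consist of all coordinates except $w$ and $z_1$. Then $X_I^a$ does not depend on $a$, so $R$ and $\tau$ are automorphisms of $X_I$, and $R\tau R^{-1}\tau$ is fiberwise. Lemma~\ref{L:fiber} gives a solution $x$ of \eqref{E:system} such that this commutator induces $S^{x_1}$ on $Y$. Since $S$ has infinite order, \eqref{E:four} forces $x_1=4$. By Lemma~\ref{L:tree} the tree is ill-founded.
\end{proof}

\end{document}
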